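\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide,esint,enumerate,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{rk}[defn]{Remark}
\newtheorem{claim}{Claim}

\def\RR{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\Co{\mathcal{C}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\begin{document}
\title{A lower bound on the group at infinity of ALE metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group at infinity of a non-flat Ricci-flat ALE manifold of dimension $n$ has order greater than $cn$, where $c>0$ is universal. Nothing is assumed on the holonomy or on the topology, and Calabi's metrics show that the linear growth is optimal. More generally, if $\Gamma\subset O(n)$ acts freely on the sphere and $1<|\Gamma|\leq cn$, then the only noncollapsed $\RCD(0,n)$ space asymptotic to $\RR^n/\Gamma$ is the cone itself, and this cone is not a noncollapsed Ricci limit space. In high dimension, there is therefore no analogue of the Eguchi-Hanson metric asymptotic to $\RR^n/\{\pm1\}$, and $\mathbb{T}^n/\{\pm1\}$ cannot be desingularized with Ricci curvature bounded from below. The proof propagates harmonic coordinates from infinity to the interior by means of dimension-free heat kernel estimates.
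\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A complete manifold is asymptotically locally Euclidean (ALE) if its end converges at a polynomial rate to a flat cone $\RR^n/\Gamma$, where the finite group $\Gamma\subset O(n)$ acts freely on $\Sph^{n-1}$. Ricci-flat ALE metrics are the bubbles responsible for isolated orbifold singularities in limits of Einstein metrics \cite{BKN}. They are also the critical points of the functional $\lambda_{\operatorname{ALE}}$ of Deruelle and Ozuch \cite{DO}, whose \L{}ojasiewicz inequality describes the neighborhood of any one of them. Such a local theory leaves the global question untouched: for which groups $\Gamma$ does a Ricci-flat ALE metric exist at all?

\subsection*{The group at infinity of a Ricci-flat ALE metric}

Much is known under special holonomy. Kronheimer \cite{Kro} realized every finite subgroup of $SU(2)$, the case $\Gamma=\{\pm1\}$ being the Eguchi-Hanson metric. For $\Gamma\subset SU(n/2)$, crepant resolutions of $\mathbb{C}^{n/2}/\Gamma$ carry Ricci-flat ALE metrics \cite{Joy}. By the Reid-Tai criterion \cite{Reid}, such a resolution can only exist if $\Gamma$ contains an element of age one, and this forces $|\Gamma|\geq n/2$. Equality holds for Calabi's metric on the canonical bundle of $\mathbb{CP}^{n/2-1}$ \cite{Cal}.

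Without special holonomy, one would like to use that a Ricci-flat ALE metric has zero mass. However, the positive mass theorem fails for ALE manifolds \cite{LeB}. It is available when the manifold has a spin structure admitting parallel spinors at infinity \cite{Nak,Dah}, a condition that no manifold asymptotic to $\RR^{4j+2}/\{\pm1\}$, $j\geq1$, satisfies. Other rigidity results assume a torus symmetry \cite{ADN} or a bound on the kernel of the Lichnerowicz operator \cite{Law}. Our first theorem says that, up to a universal constant, the algebraic bound holds for every Ricci-flat ALE metric.

\begin{theo}\label{theo-A}
There exists a universal constant $c>0$ with the following property. Let $(M^n,g)$ be a non-flat Ricci-flat ALE manifold with group at infinity $\Gamma$. Then
$$|\Gamma|>c\,n.$$
In particular, if $n$ is large, no Ricci-flat ALE manifold is asymptotic to $\RR^n/\{\pm1\}$.
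\end{theo}

Since the asymptotic volume ratio of $M$ is $1/|\Gamma|$, Calabi's metrics have the largest volume growth among non-flat Ricci-flat ALE metrics, up to a factor independent of $n$.

\subsection*{Rigidity of flat cones under a lower Ricci bound}

Theorem \ref{theo-A} turns out to require neither the Einstein equation, nor a rate of convergence at infinity, nor smoothness. The following statement may be seen as a Riemannian counterpart of Schlessinger's rigidity of isolated quotient singularities \cite{Sch}.

\begin{theo}\label{theo-B}
Let $\Gamma\subset O(n)$ act freely on $\Sph^{n-1}$, with $1<|\Gamma|\leq cn$. Let $X$ be a noncollapsed $\RCD(0,n)$ space with an asymptotic cone isometric to $\RR^n/\Gamma$. Then $X$ is isometric to $\RR^n/\Gamma$.
\end{theo}

Allowing singular spaces lets us run a blow-up argument, which gives a local result.

\begin{theo}\label{theo-C}
Let $\Gamma$ be as in Theorem \ref{theo-B}. There exists $\delta>0$ such that no complete Riemannian $n$-manifold with $\Ric\geq-\delta$ contains a unit ball which is $\delta$-close, in the pointed Gromov-Hausdorff sense, to the unit ball of $\RR^n/\Gamma$.

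Consequently, $\RR^n/\Gamma$ is not a tangent cone of any noncollapsed Ricci limit space. In particular, for $n$ large, the flat orbifold $\mathbb{T}^n/\{\pm1\}$ is not a limit of $n$-manifolds with Ricci curvature uniformly bounded from below.
\end{theo}

By contrast, $\mathbb{T}^4/\{\pm1\}$ is a limit of Ricci-flat K3 surfaces. Obstructions to desingularizing an Einstein orbifold by Einstein metrics, involving the curvature of the orbifold, were found in \cite{Biq,Ozu,Yao}. Under a lower Ricci bound alone, the obstructions we are aware of are topological, the basic example being the cone over $\mathbb{RP}^2$ \cite{Sim,BPS}. Theorem \ref{theo-C} is of a different nature, since $\mathbb{C}^{n/2}/\{\pm1\}$ is resolved by a single blow-up. Noncollapsing is essential here, see \cite[Theorem A.1]{Rei}. In dimension $4$, Zhou \cite{Zho} realized the cone over every spherical space form of a suitable small radius as an asymptotic cone with $\Ric\geq0$, and asked for which groups the radius can approach $1$. For the same question in dimension $n$, Theorem \ref{theo-C} shows that it cannot when $1<|\Gamma|\leq cn$.

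\begin{rk}
We prove these results with $c=10^{-9}$ and make no attempt to optimize this value. They only have content in high dimension. In particular, they do not address the conjecture of \cite{BKN} in dimension $4$, and we do not know whether the sharp form of Theorem \ref{theo-A} is $|\Gamma|\geq n/2$.
\end{rk}

\subsection*{Pushing the asymptotic chart inwards}

The end of an ALE space has a cover with group $\Gamma$, on which there are equivariant harmonic coordinates. Suppose that this structure is known on the exterior of a mean convex hypersurface of radius $R$. A harmonic error created at this hypersurface decays like $(R/r)^{n-2}$, so it is confined to a layer of thickness about $R/n$. Heat emitted slightly below the layer crosses it in time about $(R/n)^2$. On the other hand, the sheets of the cover are at distance about $R/|\Gamma|$ or more from each other. If $|\Gamma|\ll n$, heat leaves the layer before it can mix the sheets, and the heat kernel tells us how to extend the cover below the layer. Solving a Dirichlet problem on the extended cover then restores the estimates on the coordinates. The process can only stop at the vertex of a cone. On Calabi's metric, the two lengths $R/n$ and $R/|\Gamma|$ are comparable.

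Every constant in this argument has to be independent of the dimension, and our main tool for this is Wang's Harnack inequality \cite{Wan}. To remove the rate of convergence, we use an identity of Colding for the Green function \cite{Col}, integral Hessian estimates in the style of Cheeger-Colding \cite{CC}, and the isoperimetric theory of \cite{ANP,APPS}. We also use the classical device of applying volume comparison to a finite cover, as in \cite{And}.

\subsection*{Outline of paper}

Section \ref{sec-def} introduces radial functions and harmonic charts, and contains an estimate on the orbits of $\Gamma$. Section \ref{sec-prop} is the core of the paper: Proposition \ref{prop-step} enlarges a chart, and Theorem \ref{theo-crit} is the resulting rigidity criterion. Theorem \ref{theo-A} follows in Section \ref{sec-ALE}. A reader interested only in this theorem may assume that all spaces are smooth and stop there. In Section \ref{sec-gen}, we show that convergence to a flat cone always has a rate, and we prove Theorem \ref{theo-B}. Section \ref{sec-lim} is devoted to Theorem \ref{theo-C}. Appendix \ref{app} lists the known facts (A1)--(A6) on $\RCD$ spaces that we use.

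\section{Radial functions and harmonic charts}\label{sec-def}

Throughout the paper, $\Gamma\subset O(n)$ acts freely on $\Sph^{n-1}$, and its order $k$ satisfies
\begin{equation}\label{small-group}
2\leq k\leq cn,\qquad c:=10^{-9}.
\end{equation}
We let $\Co:=\RR^n/\Gamma$ and $\Co^*:=\Co\setminus\{0\}$, and we view points of $\Co$ as orbits in $\RR^n$. The unit ball of $\Co$ has volume $\theta:=\omega_n/k$.

\subsection{Main definitions}

Let $X$ be a noncollapsed $\RCD(0,n)$ space with Euclidean volume growth, for instance a complete $n$-manifold with $\Ric\geq0$ and $\AVR>0$. Differential inequalities are meant in the weak sense, and gradient bounds hold almost everywhere.

\begin{defn}[Radial function]
A \emph{radial function} on $X$ is a proper $1$-Lipschitz function $r:X\to[0,\infty)$ such that
\begin{enumerate}[\rm(R1)]
\item $\Delta r^2\geq 2n$,
\item for all $p\in X$ and $t>0$, there is $q\in X$ with $d(p,q)=t$ and $r(q)=r(p)+t$.
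\end{enumerate}
\end{defn}

The chain rule, (R1) and $|\nabla r^2|^2\leq4r^2$ provide two barriers on $\{r>0\}$:
\begin{equation}\label{barriers}
\Delta r^{2-n}\leq0,\qquad \Delta r^{4-n}\leq-2(n-4)\,r^{2-n}.
\end{equation}

A continuous map $\Phi:U\to\Co^*$ on an open subset of $X$ determines a $\Gamma$-cover
$$\widetilde U:=\{(p,z)\in U\times\RR^n\,|\,z\in\Phi(p)\}$$
and an equivariant map $x:\widetilde U\to\RR^n\setminus\{0\}$, $x(p,z):=z$, which we call the lift of $\Phi$. Conversely, a nowhere vanishing equivariant map on a $\Gamma$-cover is the lift of a map to $\Co^*$. Functions on $X$ and their pull-backs to a cover are denoted by the same letter. We say that $\Phi$ is harmonic if $x$ is, and we set
$$\|d\Phi\|=\|dx\|:=\sup_{|\xi|=1}|\nabla\langle x,\xi\rangle|.$$

\begin{defn}[Chart]
Let $r$ be a radial function and $R>0$. An \emph{$R$-chart} is a harmonic map $\Phi:\{r>R\}\to\Co^*$ such that
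\begin{enumerate}[\rm(C1)]
\item $\|d\Phi\|\leq2$ and $|\Phi|\geq r/2$,
\item $\|d\Phi\|\leq1+o(1)$ and $r^2\leq|\Phi|^2+o(1)$ at infinity,
\item for every $T\geq R$, the associated cover of $\{r>T\}$ has a $\Gamma$-invariant connected component.
\end{enumerate}
\end{defn}

\subsection{Orbits of a free action}

The group will only enter our estimates through the following lemma.

\begin{lemma}\label{lem-orbit}
For every $m\in\RR^n\setminus\{0\}$,
$$\min_{\gamma\neq1}|\gamma m-m|\geq\frac{2|m|}{3k},\qquad\sum_{\gamma\neq1}\frac1{|\gamma m-m|^2}\leq\frac{6k^2}{|m|^2}.$$
\end{lemma}

\begin{proof}
Assume $|m|=1$, and let $\delta>0$ be such that the symmetric set $S:=\{\gamma\,|\,|\gamma m-m|\leq\delta\}$ is not reduced to $\{1\}$. The subgroup generated by $S$ fixes no nonzero vector, so the orbit of $m$ under this subgroup has zero mean. Hence the subgroup contains some $\sigma$ with $|\sigma m-m|>1$, and the word length $\ell$ of $\sigma$ with respect to $S$ exceeds $1/\delta$. If $1=\sigma_0,\dots,\sigma_\ell=\sigma$ is a geodesic in the Cayley graph, the sets $\sigma_{3j}S$ are pairwise disjoint. Thus $|S|\leq3k\delta$. This means that the $j$-th smallest of the numbers $|\gamma m-m|$, $\gamma\neq1$, is at least $(j+1)/(3k)$. Both estimates follow.
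\end{proof}

\section{Propagation of harmonic charts}\label{sec-prop}

The purpose of this section is to enlarge the domain of a chart by a definite proportion.

\begin{prop}\label{prop-step}
Assume that $X$ has a radial function $r$ and an $R$-chart. Then either $X$ has a connected $\Gamma$-cover, or it has a $(1-\frac{50}{n})R$-chart.
\end{prop}

We fix an $R$-chart $\Phi$ with lift $x$, and we set
$$\lambda:=400,\qquad K:=3000,\qquad s:=\frac{\lambda R}{n}.$$
By \eqref{small-group},
\begin{equation}\label{scales}
\frac kR\leq\frac{4\cdot10^{-7}}{s},\qquad s\leq2\cdot10^{-7}R.
\end{equation}
Since $(n-4)/(R+3s)\geq n/(2R)$, we also have
\begin{equation}\label{decay}
\left(\frac ab\right)^{n-2}\leq\left(\frac ab\right)^{n-4}\leq\exp\left(-200\,\frac{b-a}{s}\right)\quad\text{for }0<a<b\leq R+3s.
\end{equation}

\subsection{Concentration of the heat kernel}

Let $P_t$ be the heat semigroup of $X$. For $m\in\RR^n$ and a nonnegative quadratic form $Q$ on $\RR^n$, define
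\begin{gather*}
D(m,Q):=\{p\,|\,r(p)>R\text{ and }Q(z-m)<1\text{ for some }z\in\Phi(p)\},\\
\zeta_{m,Q}:=\frac1{s^2}\int_{s^2}^{2s^2}P_t\mathbf 1_{D(m,Q)}\,dt.
\end{gather*}
The function $\zeta_{m,Q}$ is defined on the whole of $X$. By (A4) and the heat equation,
\begin{equation}\label{zeta-bounds}
0\leq\zeta_{m,Q}\leq1,\qquad|\nabla\zeta_{m,Q}|\leq s^{-1},\qquad|\Delta\zeta_{m,Q}|\leq s^{-2}.
\end{equation}
Moreover,
\begin{equation}\label{disjoint}
\zeta_{m,Q}+\zeta_{m',Q'}\leq1\quad\text{if }D(m,Q)\cap D(m',Q')=\emptyset.
\end{equation}

\begin{lemma}\label{lem-conc}
Assume that $r(q)\geq R+s$, $m\in\Phi(q)$ and $\tr Q\leq10^{-6}s^{-2}$. Then $\zeta_{m,Q}(p)\geq9/10$ whenever $d(p,q)\leq3s$.
\end{lemma}

\begin{proof}
Set $F:=1$ on $\{r\leq R\}$ and
$$F:=\min\Big\{1,\ \min_{z\in\Phi(\cdot)}Q(z-m)+2(R/r)^{n-2}\Big\}\quad\text{on }\{r>R\}.$$
This is a Lipschitz function, equal to $1$ in a neighborhood of $\{r\leq R\}$. Diagonalizing $Q$ and using that $x$ is harmonic with $\|dx\|\leq2$, we get $\Delta\big(Q(x-m)\big)\leq8\tr Q$. Upper bounds on the Laplacian pass to finite minima, so \eqref{barriers} gives $\Delta F\leq8\tr Q$ on $X$. Let $\chi:=1-\mathbf 1_{D(m,Q)}$, so that $\chi\leq F$. By \eqref{decay}, for $t\in[s^2,2s^2]$,
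$$P_t\chi(q)\leq F(q)+8t\tr Q\leq2e^{-200}+16\cdot10^{-6}.$$
The Harnack inequality \eqref{harnack} now yields $(P_t\chi(p))^2\leq e^{9/2}P_t\chi(q)\leq10^{-2}$.
\end{proof}

The first consequence is that the region $\{r\leq R\}$, on which we have no chart, offers no shortcut between distant parts of the cone.

\begin{lemma}\label{lem-shortcut}
Let $q,q'\in\{r\geq R+s\}$ be at distance at most $3s$ from a common point $p\in X$. Then $d_{\Co}(\Phi(q),\Phi(q'))\leq Ks$.
\end{lemma}

\begin{proof}
Choose $m\in\Phi(q)$ and $m'\in\Phi(q')$ realizing the distance, and assume that $|m-m'|>Ks$. Define
$$Q(v):=4\sum_{\gamma\in\Gamma}\frac{\langle v,\gamma m'-m\rangle^2}{|\gamma m'-m|^4},$$
and define $Q'$ by exchanging $m$ and $m'$. If $Q(z-m)<1$, then $\langle z-m,\gamma m'-m\rangle<\frac12|\gamma m'-m|^2$, that is $|z-m|<|z-\gamma m'|$, for every $\gamma$. On $D(m,Q)$, the map $\Phi$ is therefore strictly closer to $\Phi(q)$ than to $\Phi(q')$. The opposite holds on $D(m',Q')$, so these two sets are disjoint.

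Our choice of $m$ and $m'$ ensures that $|\gamma m'-m'|\leq2|\gamma m'-m|$. Since $|m'|\geq R/2$, Lemma \ref{lem-orbit} and \eqref{scales} give
$$\tr Q'=\tr Q=\sum_{\gamma}\frac4{|\gamma m'-m|^2}\leq\frac4{K^2s^2}+\frac{384k^2}{R^2}\leq\frac{10^{-6}}{s^2}.$$
By Lemma \ref{lem-conc}, both $\zeta_{m,Q}(p)$ and $\zeta_{m',Q'}(p)$ are at least $9/10$. This contradicts \eqref{disjoint}.
\end{proof}

\subsection{Extension of the cover}

Let $E:=\{r>R-s\}$.

\begin{lemma}\label{lem-ext}
There is a locally Lipschitz map $f:E\to\Co^*$ with $|f|\geq R/4$ which coincides with $\Phi$ on $\{r\geq R+2s\}$ and satisfies
\begin{equation}\label{center}
\zeta_{m,Q}(p)\geq9/10\quad\text{if }p\in E,\ m\in f(p)\text{ and }\tr Q\leq(2Ks)^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Cover the compact set $\{R-s\leq r\leq R+s\}$ by finitely many balls $B(p_j,s)$ centered on it. By (R2), there are points $q_j$ with $r(q_j)=R+s$ and $d(p_j,q_j)\leq2s$. Take a locally Lipschitz partition of unity $\varphi_0,(\varphi_j)_{j\geq1}$ on $E$, subordinate to $\{r>R+s\}$ and to these balls. We want $f(p)$ to be the barycenter of $\Phi(p)$ with weight $\varphi_0(p)$ and of the points $\Phi(q_j)$ with weights $\varphi_j(p)$.

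All the points with nonzero weight are of the form $\Phi(q)$ with $r(q)\geq R+s$ and $d(p,q)\leq3s$. By Lemma \ref{lem-shortcut}, their mutual distances are at most $Ks$. By Lemma \ref{lem-orbit} and \eqref{scales}, two distinct points of such an orbit are at distance at least $R/(3k)\geq100Ks$. Hence the ball of radius $10Ks$ around $\Phi(q)$ in $\Co$ is a Euclidean ball. The barycenter is thus well defined, locally Lipschitz in $p$, and at distance at most $Ks$ from $\Phi(q)$. In particular $|f|\geq R/2-Ks\geq R/4$.

Given $m\in f(p)$, choose $m_0\in\Phi(q)$ with $|m-m_0|\leq Ks$. If $\tr Q\leq(2Ks)^{-2}$, then $Q(m-m_0)\leq1/4$, so that $D(m_0,4Q)\subset D(m,Q)$. Lemma \ref{lem-conc} applies to $4Q$ and gives \eqref{center}.
\end{proof}

Let $\widetilde E\to E$ be the cover associated with $f$, and let $\tilde f$ be the lift of $f$. We have no useful bound on the derivatives of $\tilde f$. The following cut-off functions make up for this.

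\begin{lemma}\label{lem-cutoff}
Let $p\in\widetilde E$, $m:=\tilde f(p)$ and $|\xi|=1$. There is a function $\zeta$ on $X$ satisfying \eqref{zeta-bounds} and $\zeta(p)\geq9/10$, such that
$$|\langle\tilde f-m,\xi\rangle|\leq8Ks$$
on the connected component $U$ of $p$ in $\{\zeta>1/4\}\subset\widetilde E$.
\end{lemma}

\begin{proof}
Take $\zeta:=\zeta_{m,Q}$ with
$$Q(v):=\frac{\langle v,\xi\rangle^2}{16K^2s^2}+36\sum_{\gamma\neq1}\frac{\langle v,\gamma m-m\rangle^2}{|\gamma m-m|^4}.$$
Lemma \ref{lem-orbit} and \eqref{scales} give $\tr Q\leq(4Ks)^{-2}+3456k^2R^{-2}\leq(2Ks)^{-2}$. Hence $\zeta(p)\geq9/10$ by \eqref{center}. It is enough to prove that $Q(\tilde f-m)<4$ on $U$.

Otherwise, by connectedness, there is $p'\in U$ such that $m':=\tilde f(p')$ satisfies $Q(m'-m)=4$. The sets $\{Q(\cdot-m)<1\}$ and $\{Q(\cdot-m')<1\}$ are disjoint and contained in $\{Q(\cdot-m)<9\}$. Every point $z$ of this last set satisfies $|z-m|<|z-\gamma m|$ for all $\gamma\neq1$, so it meets each orbit at most once. Therefore $D(m,Q)$ and $D(m',Q)$ are disjoint. By \eqref{disjoint} and \eqref{center}, $\zeta(p')\leq1-\zeta_{m',Q}(p')\leq1/10$, which is impossible in $U$.
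\end{proof}

\subsection{Harmonic replacement}

We now replace $\tilde f$ by a harmonic map and recover the bounds (C1).

\begin{proof}[Proof of Proposition \ref{prop-step}]
If $E=X$, then $\widetilde E$ is a $\Gamma$-cover of $X$, and it is connected by (C3). Assume from now on that $E\neq X$. Choose a finite union $Z$ of closed balls which is contained in $\{r<R-\frac34s\}$ and whose interior contains $\{r\leq R-s\}$. Let $W\subset\widetilde E$ be the preimage of $X\setminus Z$, and let $x':\overline W\to\RR^n$ solve
$$\Delta x'=0\text{ in }W,\qquad x'=\tilde f\text{ on }\partial W,\qquad x'-\tilde f\to0\text{ at infinity}.$$
The solution is obtained by exhaustion. Indeed, $\tilde f$ is harmonic outside a compact set, so the Sobolev inequality bounds the energy of the approximations of $x'-\tilde f$, and \eqref{barriers} makes them decay uniformly. By (A2), $x'$ is continuous up to $\partial W$. It is equivariant by uniqueness. With $J:=\max|x'-\tilde f|$, the maximum principle gives
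\begin{equation}\label{diff-decay}
|x'-\tilde f|\leq J\left(\frac{R+2s}{r}\right)^{n-2}\quad\text{on }\{r\geq R+2s\}.
\end{equation}
Together with the interior gradient estimate, this shows that $x'$ inherits (C2) from $x$.

\begin{claim}\label{claim-1}
$J\leq16Ks$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-1}]
We may assume that $J>0$. By \eqref{diff-decay}, the maximum is attained at some $p\in W$ with $r(p)\leq R+2s$. Let $\xi$ be the direction of $x'(p)-\tilde f(p)$, and let $m$, $\zeta$, $U$ be given by Lemma \ref{lem-cutoff}. The harmonic function $v:=\langle x'-m,\xi\rangle$ satisfies $v(p)=J$, and $v\leq8Ks+|x'-\tilde f|$ on $U\cap W$. Define
$$\psi:=\frac43(1-\zeta)+e^{-200}+\frac23\cdot\frac{(R+3s)^2-r^2}{ns^2}.$$
By \eqref{zeta-bounds} and (R1), $\Delta\psi\leq0$. We claim that $v\leq8Ks+J\psi$ on the boundary of the relatively compact set $U\cap W\cap\{r<R+3s\}$. There are three cases.
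\begin{itemize}
\item On $\partial U$, we have $\zeta=1/4$, hence $\psi\geq1$.
\item On $\partial W$, we have $x'=\tilde f$ and $\psi\geq0$.
\item On $\{r=R+3s\}$, we have $|x'-\tilde f|\leq e^{-200}J\leq J\psi$ by \eqref{diff-decay} and \eqref{decay}.
\end{itemize}
The same inequality therefore holds at $p$. Since $r(p)>R-s$, we have $(R+3s)^2-r(p)^2\leq9Rs$, and so $\psi(p)\leq\frac2{15}+e^{-200}+\frac6\lambda\leq\frac12$. Thus $J\leq8Ks+J/2$.
\end{proof}

\begin{claim}\label{claim-2}
$\|dx'\|^2\leq10^{17}$ on $\{r>R-s/2\}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-2}]
Let $r(p)\geq R-s/2$ and $|\xi|=1$. Take again $m$, $\zeta$, $U$ from Lemma \ref{lem-cutoff} and $v:=\langle x'-m,\xi\rangle$. By Claim \ref{claim-1}, $|v|\leq24Ks$ on $U\cap W$. Consider
$$\eta:=\zeta-\frac14-\left(\frac{R-\frac34s}{r}\right)^{n-2},\qquad U':=U\cap\{\eta>0\}.$$
Then $\eta(p)>1/2$ by \eqref{decay}, the closure of $U'$ lies in $W$, and $\eta=0$ on $\partial U'$. On $U'$, we have $\eta\leq1$, $\Delta\eta\geq-s^{-2}$ and $|\nabla\eta|\leq s^{-1}+2n/R\leq3\lambda/s$. The Bochner inequality gives
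\begin{align*}
\Delta(\eta^2|\nabla v|^2)&\geq2\eta^2|\nabla^2v|^2-8\eta|\nabla\eta||\nabla v||\nabla^2v|+2\left(|\nabla\eta|^2-s^{-2}\right)|\nabla v|^2\\
&\geq-\left(6|\nabla\eta|^2+2s^{-2}\right)|\nabla v|^2\geq-56\lambda^2s^{-2}|\nabla v|^2.
\end{align*}
Hence $\eta^2|\nabla v|^2+28\lambda^2s^{-2}v^2$ is subharmonic on $U'$. Its first term tends to $0$ at $\partial U'$ and is at most $1+o(1)$ at infinity. By the maximum principle, the sum is at most $1+28\lambda^2(24K)^2\leq10^{17}/4$. Therefore $|\nabla v|^2\leq10^{17}$ in a neighborhood of $p$.
\end{proof}

Set $R_1:=R-s/4$. The functions $|\nabla\langle x',\xi\rangle|^2$ are subharmonic. By Claim \ref{claim-2}, (C2), \eqref{barriers} and \eqref{decay}, and since $10^{17}e^{-50}\leq1$,
\begin{equation}\label{new-gradient}
\|dx'\|^2\leq1+10^{17}\left(\frac{R-s/2}{r}\right)^{n-2}\leq1+\left(\frac{R_1}{r}\right)^{n-2}\quad\text{on }\{r>R_1\}.
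\end{equation}
It follows that $\Delta(r^2-|x'|^2)\geq-2n(R_1/r)^{n-2}$ there. The function $r^2-|x'|^2$ is at most $R_1^2$ on $\{r=R_1\}$ and at most $o(1)$ at infinity. The second barrier in \eqref{barriers} then gives
$$r^2-|x'|^2\leq\frac n{n-4}R_1^2\left(\frac{R_1}{r}\right)^{n-4}\quad\text{on }\{r>R_1\}.$$
On $\{r>R-s/8\}$, the right-hand side is at most $2e^{-25}r^2$, so that $|x'|\geq r/2$. In view of \eqref{new-gradient}, $x'$ is the lift of a harmonic map $\{r>R-s/8\}\to\Co^*$ satisfying (C1) and (C2). Its cover agrees with that of $\Phi$ over $\{r>R+2s\}$, so (C3) holds as well. Finally, $s/8=50R/n$.
\end{proof}

\subsection{A rigidity criterion}

\begin{theo}\label{theo-crit}
Let $\Gamma$ satisfy \eqref{small-group}, and let $X$ be a noncollapsed $\RCD(0,n)$ space with $\AVR(X)=1/k$. If $X$ admits a radial function and an $R$-chart for some $R>0$, then $X$ is a metric cone.
\end{theo}

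\begin{proof}
A connected $\Gamma$-cover of $X$ would be a noncollapsed $\RCD(0,n)$ space with asymptotic volume ratio $1$, hence would be $\RR^n$ by (A1). This is impossible, because a finite group of isometries of $\RR^n$ has a fixed point. By iterating Proposition \ref{prop-step}, we thus obtain $R$-charts with $R$ arbitrarily small. If $r$ had a positive minimum, one of these charts would be defined on all of $X$ and would again give a connected $\Gamma$-cover. Hence $r(p)=0$ for some $p\in X$.

Let $d_p:=d(p,\cdot)$. The function $r^2-d_p^2$ is nonpositive, vanishes at $p$, and is subharmonic by (R1) and Laplacian comparison. By the strong maximum principle, $r=d_p$ and $\Delta d_p^2=2n$. Integrating over balls shows that $t^{-n}\vol B(p,t)$ is constant, and $X$ is a cone by (A1).
\end{proof}

\section{The case of ALE metrics}\label{sec-ALE}

Recall that $(M^n,g)$ is ALE of order $\tau$ with group $\Gamma$ if it is complete and if the complement of a compact set is identified with the complement of a ball in $\RR^n/\Gamma$, in such a way that $\partial^j(g-g_e)=O(\rho^{-\tau-j})$ for all $j$. Here $g_e$ is the flat metric, $y$ denotes the Euclidean coordinates and $\rho:=|y|$. By \cite{BKN}, a Ricci-flat ALE metric is ALE of order at least $n-1$. If the group is trivial, the metric is flat by Bishop-Gromov. Theorem \ref{theo-A} is therefore a consequence of the following statement.

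\begin{prop}
If $\Gamma$ satisfies \eqref{small-group}, there is no ALE manifold of order $\tau>2$ with group $\Gamma$ and $\Ric\geq0$.
\end{prop}

\begin{proof}
Suppose that $(M,g)$ is such a manifold. We may assume that $\tau<3$. For $L$ large, the hypersurface $\{\rho=L\}$ has mean curvature $(n-1)/L+O(L^{-1-\tau})$. This exceeds $(n-1)/\ell$, where $\ell:=L+AL^{1-\tau}$ and $A$ is a large constant. Let
$$r_L:=\ell-d(\cdot,\{\rho\geq L\}).$$
By Riccati comparison, $r_L>0$ and $\Delta r_L\geq(n-1)/r_L$ inside the hypersurface. Hence $\Delta r_L^2\geq2n$ there. Since $|\nabla\rho|=1+O(\rho^{-\tau})$, we also have $r_L=\rho+O(\rho^{1-\tau})$ on the end for $\rho\leq L$, uniformly in $L$. Moving along a shortest geodesic to $\{\rho=L\}$ increases $r_L$ at unit speed. A subsequential limit as $L\to\infty$ is thus a radial function $r=\rho+O(\rho^{1-\tau})$.

On the cover of the end, $\Delta y=O(\rho^{-1-\tau})$. As $0<\tau-1<n-2$, the standard theory of the Laplacian in weighted spaces gives a harmonic map $x$ with $x-y=O(\rho^{1-\tau})$ and $\nabla(x-y)=O(\rho^{-\tau})$. We make it equivariant by averaging. Then $\|dx\|=1+O(\rho^{-\tau})$ and $r^2-|x|^2=O(\rho^{2-\tau})$, so $x$ is the lift of an $R$-chart for $R$ large. By Theorem \ref{theo-crit}, $M$ is a cone. Being smooth, it is $\RR^n$, which contradicts $k\geq2$.
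\end{proof}

\section{Rigidity of flat cones: the general case}\label{sec-gen}

In this section, $X$ is as in Theorem \ref{theo-B}, so that $\AVR(X)=1/k$. In order to apply Theorem \ref{theo-crit}, we have to construct a radial function and a chart. The difficulty is that (C2) requires a rate of convergence to the cone. We obtain it from the fact that the cover of the end has exactly Euclidean volume growth.

From now on, constants may depend on $X$ and $n$, and we write $\lesssim$ for an inequality up to such a constant. We fix $o\in X$ and set
$$d_o:=d(o,\cdot),\qquad\beta:=\frac{n-4}2>8.$$

\subsection{The cover at infinity}

\begin{lemma}\label{lem-isolated}
There is $\delta_0>0$ with the following property. If the unit ball of a noncollapsed $\RCD(0,n)$ cone has volume at least $\theta$ and is at pointed Gromov-Hausdorff distance at most $\delta_0$ from the unit ball of $\Co$, then this cone is isometric to $\Co$.
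\end{lemma}

\begin{proof}
Consider a sequence of cones with unit balls of volume at least $\theta$, whose cross-sections $Y_j$ converge to $\Sph^{n-1}/\Gamma$. By (A1), $Y_j$ is homeomorphic to $\Sph^{n-1}/\Gamma$ for $j$ large. Its universal cover is a noncollapsed $\RCD(n-2,n-1)$ space of volume at least that of $\Sph^{n-1}$, hence is the round sphere. So $Y_j=\Sph^{n-1}/\Gamma_j$ with $|\Gamma_j|=k$. There are only finitely many such quotients up to isometry, so $Y_j=\Sph^{n-1}/\Gamma$ for $j$ large.
\end{proof}

The asymptotic cones of $X$ form a connected set and have the same volume. By Lemma \ref{lem-isolated}, they all equal $\Co$. At each scale $L=2^j$, choose an $o(L)$-Gromov-Hausdorff approximation from $X$ to $\Co$, and make it continuous on a large annulus by taking barycenters, as in Lemma \ref{lem-ext}. By compactness, after composing inductively with isometries of $\Co$, two consecutive approximations are $o(L)$-close. Interpolating between them gives a continuous map from some $\{d_o>R_0\}$ to $\Co^*$, which is an $o(L)$-approximation on $\{L/A<d_o<AL\}$ for every fixed $A$.

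Let $N\to\{d_o>R_0\}$ be the associated $\Gamma$-cover and $y:N\to\RR^n$ the lift. Through $y/L$, the rescaled spaces $L^{-1}N$ converge equivariantly to $\RR^n\setminus\{0\}$. Chains of small balls in a Euclidean annulus can therefore be lifted to $N$. This shows that $N$ satisfies (C3), and that a scale-invariant Poincar\'e inequality holds on its large annuli, with a slightly larger annulus on the right-hand side. We assume that $R_0$ is large enough for this to apply at all scales above $R_0$.

We denote by $A_L$ the annulus $\{L/4<d_o<4L\}$, in $X$ or in $N$. Each argument below starts on $\{L/10<d_o<10L\}$ and shrinks this annulus slightly a finite number of times, which we do not record. We will often use that an equivariant map to $\RR^n$ has mean zero on $A_L$, since $\Gamma$ fixes no nonzero vector.

\subsection{Decay estimates on harmonic coordinates}

\begin{lemma}\label{lem-green}
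Let $|e|=1$. For $L$ large, there is a function $h$ on $A_L\subset N$ such that $L^{-2}h$ converges to $|z-20e|^2$, uniformly and strongly in $W^{1,2}$ after rescaling, and
$$|\nabla h|\lesssim L,\qquad|\Delta h|\lesssim1,\qquad\fint_{A_L}|\nabla^2h-2g|^2\lesssim L^{-2\beta}.$$
\end{lemma}

\begin{proof}
Choose a regular point $q\in N$ with $y(q)=20Le+o(L)$. Let $G$ be the Dirichlet Green function of $N$ with pole $q$, normalized by $-\Delta G=n(n-2)\omega_n\delta_q$. The sum of its translates under $\Gamma$ is dominated by the Green function of $X$. Hence $G\lesssim d^{2-n}$, where $d$ is the distance in $X$ to the projection of $q$. By (A5), a limit of $L^{n-2}G$ as $L\to\infty$ is harmonic on $\RR^n\setminus\{0,20e\}$, has the standard pole at $20e$, is bounded near $0$ and decays at infinity. It is therefore $|z-20e|^{2-n}$.

Set $h:=G^{2/(2-n)}$ and $a:=|\nabla h|^2/(4h)$. Then $\Delta h=2na$, so that $B:=\nabla^2h-2ag$ is trace-free. The Bochner inequality for $h$ reads $2h\Delta a+(4-2n)\langle\nabla h,\nabla a\rangle\geq|B|^2$. Equivalently, as in \cite{Col},
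\begin{equation}\label{colding}
\Delta\big((a-1)G\big)\geq\frac G{2h}|B|^2.
\end{equation}
We test \eqref{colding} against a good cut-off function $\psi$ which vanishes on $\{d_o\leq2R_0\}$, on $B(q,t)$ and on $\{d_o\geq2T\}$, and equals $1$ on $\{3R_0\leq d_o\leq T\}\setminus B(q,2t)$. Three regions contribute to $\int(a-1)G\Delta\psi$.
\begin{itemize}
\item On $\{2R_0<d_o<3R_0\}$, we have $|\nabla G|\lesssim G\lesssim L^{2-n}$. Thus $aG\lesssim hG=G^{\frac{n-4}{n-2}}$, and the contribution is $O(L^{4-n})$.
\item As $t\to0$ with $q$ fixed, $t^{n-2}G$ converges to $|z|^{2-n}$ on the tangent cone $\RR^n$. The mean of $|a-1|$ on $B(q,2t)\setminus B(q,t)$ tends to $0$ by (A5), and so does the contribution.
\item Along a sequence $T\to\infty$ with $q$ fixed, $T^{n-2}G$ converges to a nonnegative decaying harmonic function on $\RR^n\setminus\{0\}$, that is, to $\kappa|z|^{2-n}$. The flux of $G$ through the first region is $O(L^{2-n})$, so $\kappa=1+O(L^{2-n})$. Since $a\to\kappa^{2/(2-n)}$ in mean, the limiting contribution is $O(L^{2-n})$.
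\end{itemize}
On $A_L$, the weight $G/h$ is comparable to $L^{-n}$, so we obtain $\fint_{A_L}|B|^2\lesssim L^{4-n}$. Differentiating $|\nabla h|^2=4ha$ gives $2h\nabla a=B(\nabla h)$. By the Poincar\'e inequality, $\fint_{A_L}|a-\bar a|^2\lesssim L^{4-n}$, where the mean $\bar a$ of $a$ tends to $1$. The function $h/\bar a$ has the required properties.
\end{proof}

For a map $x$ to $\RR^n$, we let $\Gram(x):=(\langle\nabla x_i,\nabla x_j\rangle)_{i,j}$.

\begin{lemma}\label{lem-local}
For $L=2^j$ large, there are uniformly Lipschitz equivariant maps $x^L:A_L\to\RR^n$, with $|x^L|=d_o+o(L)$ and $|\Delta x^L|\lesssim L^{-1}$, such that
\begin{align}
\fint_{A_L}\left(L^2|\nabla^2x^L|^2+|\Gram(x^L)-\Id|^2\right)&\lesssim L^{-2\beta},\label{local-1}\\
\fint_{A_L\cap A_{2L}}\left(L^{-2}|x^{2L}-x^L|^2+|\nabla(x^{2L}-x^L)|^2\right)&\lesssim L^{-2\beta}.\label{local-2}
\end{align}
\end{lemma}

\begin{proof}
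Let $H:=(h_1,\dots,h_n)$, where $h_i$ is given by Lemma \ref{lem-green} for the $i$-th basis vector, and set
$$x^L:=-\frac1{40Lk}\sum_{\gamma\in\Gamma}\gamma^{-1}\circ H\circ\gamma.$$
This map is equivariant. Since $\sum_\gamma\gamma^{-1}(1,\dots,1)=0$, the maps $x^L/L$ converge to the identity of $\RR^n$, and the terms $2g$ cancel in their Hessian. This gives the first bound in \eqref{local-1}. By the Poincar\'e inequality, $\Gram(x^L)$ is $O(L^{-\beta})$-close in quadratic mean to its average. This average commutes with $\Gamma$ and tends to $\Id$. Multiplying $x^L$ by its inverse square root, we obtain \eqref{local-1}.

In the same way, the matrix $(\langle\nabla x^{2L}_i,\nabla x^L_j\rangle)_{i,j}$ is $O(L^{-\beta})$-close to its average $S$, which commutes with $\Gamma$. Outside a set of relative measure $O(L^{-2\beta})$, we have $\Gram(x^L)\geq\frac12\Id$, and the $\nabla x^L_j$ form a basis of the tangent space. Hence $\nabla(x^{2L}-Sx^L)=O(L^{-\beta})$ in quadratic mean. Then $SS^t=\Id+O(L^{-\beta})$, and we may replace $S$ by the orthogonal factor of its polar decomposition. Replacing $x^{2L}$ by $S^{-1}x^{2L}$ inductively, and applying the Poincar\'e inequality to $x^{2L}-x^L$, we get \eqref{local-2}.
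\end{proof}

\begin{prop}\label{prop-global}
There exist an equivariant harmonic map $x:N\to\RR^n$ and a function $u$ on $X$ with $\Delta u=2n$ and $u=(1+o(1))d_o^2$, such that for $L=2^j$ large,
\begin{gather}
\|dx\|^2-1\lesssim L^{-\beta},\qquad u-|x|^2\lesssim L^{2-\beta}\quad\text{on }A_L,\label{global-1}\\
\fint_{A_L}\Big(\big|u-|x^L|^2\big|+\big||\nabla u|^2-4u\big|\Big)\lesssim L^{2-\beta}.\label{global-2}
\end{gather}
\end{prop}

\begin{proof}
Let $\varphi$ be a locally bounded function on $X$, or on $N$ and vanishing near $\{d_o=R_0\}$. Assume that $\fint_{A_L}|\varphi|\lesssim L^{-\alpha}$ for all large $L$, where $2<\alpha<n$. The bound $G\lesssim d^{2-n}$, the gradient estimate and a dyadic decomposition show that the Green potential $w$ of $\varphi$ satisfies
\begin{equation}\label{potential}
\fint_{A_L}\big(|w|+L|\nabla w|\big)\lesssim\sum_{1\leq2^i\leq L}L^{2-n}2^{i(n-\alpha)}+\sum_{2^i\geq L}2^{i(2-\alpha)}\lesssim L^{2-\alpha}.
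\end{equation}

Glue the maps $x^L$ with good cut-off functions pulled back from $X$. By Lemma \ref{lem-local}, the resulting equivariant map $\bar x$ satisfies $\fint_{A_L}|\Delta\bar x|\lesssim L^{-1-\beta}$. Correcting it by a Green potential, we obtain an equivariant harmonic map $x$ with
$$\fint_{A_L}\big(|x-x^L|+L|\nabla(x-x^L)|\big)\lesssim L^{1-\beta}.$$
By interior estimates, $x$ is uniformly Lipschitz near infinity. Hence $|x|=(1+o(1))d_o$ and $\fint_{A_L}|\Gram(x)-\Id|\lesssim L^{-\beta}$. The mean value inequality for the subharmonic functions $|\nabla\langle x,\xi\rangle|^2-1$ gives the first part of \eqref{global-1}.

The function $|x|^2$ descends to the end of $X$, and $\Delta|x|^2=2\tr\Gram(x)$. We cut it off near $\{d_o=R_0\}$ and apply \eqref{potential} with $\alpha=\beta$. This yields a solution of $\Delta u=2n$ on $X$ with
$$\fint_{A_L}\Big(\big|u-|x|^2\big|+L\big|\nabla(u-|x|^2)\big|\Big)\lesssim L^{2-\beta}.$$
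Interior estimates give $|\nabla u|\lesssim L$ on $A_L$. Both $u=(1+o(1))d_o^2$ and \eqref{global-2} follow. Finally, $u-|x|^2+CL^{-\beta}u$ is subharmonic on $A_L$ if $C$ is large. The mean value inequality gives the second part of \eqref{global-1}.
\end{proof}

\subsection{A radial function from isoperimetric regions}

The function $\sqrt u$ need not satisfy (R2). We use instead the distance to the boundary of large isoperimetric regions, which play the role of the coordinate spheres of Section \ref{sec-ALE}.

\begin{lemma}\label{lem-isop}
There are isoperimetric regions $\Omega\subset X$ of arbitrarily large volume $V$ such that
\begin{equation}\label{deficit}
\Per(\Omega)\leq\big(1+O(V^{-\beta/n})\big)\,n\theta^{1/n}V^{1-1/n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho:=\sqrt u$ on $\{u>1\}$, $V(t):=\vol\{u<t^2\}$ and $I(t):=\int_{\{1<\rho<t\}}|\nabla\rho|^2$. By \eqref{global-2}, $I(t)=V(t)+O(t^{n-\beta})$. Testing $\Delta u=2n$ against functions of $\rho$ gives $tI'=nV$ almost everywhere. Hence $(t^{-n}I)'=O(t^{-1-\beta})$, and $V(t)=\theta t^n(1+O(t^{-\beta}))$. By the coarea formula and \eqref{global-2} again,
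$$\int_t^{2t}\Per\{u<\sigma^2\}\,d\sigma=V(2t)-V(t)+O(t^{n-\beta}).$$
So \eqref{deficit} holds for some sublevel sets of $u$ of arbitrarily large volume $V$.

We apply the mass decomposition in (A6) to such a volume. The pointed limits of $X$ along diverging sequences of points are all $\RR^n$, by volume comparison and because $\Co^*$ is smooth. Let $V_0$ be the volume of the piece $\Omega$ which stays in $X$, and let $b:=1-1/n$. The isoperimetric inequalities of $X$ and $\RR^n$ give
$$V_0^b+k^{1/n}(V-V_0)^b\leq\big(1+O(V^{-\beta/n})\big)V^b.$$
Since $V_0^b+(V-V_0)^b\geq V^b$ and $k\geq2$, we find $V-V_0\lesssim V^{1-\beta/n}$. Thus $\Omega$ satisfies \eqref{deficit}.
\end{proof}

\begin{prop}\label{prop-radial}
There is a radial function $r$ on $X$ such that $r^2\leq u$.
\end{prop}

\begin{proof}
Let $\Omega$ be given by Lemma \ref{lem-isop}, with volume $V$ and perimeter $P$. Its mean curvature barrier $H$ in (A6) is positive, since otherwise \eqref{HK} would force $X$ to have at most linear volume growth. Let $\ell:=(n-1)/H$, and let $r_\ell$ be $\ell$ plus the signed distance to $\partial\Omega$. By (A6),
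$$r_\ell\geq0,\qquad\Delta r_\ell^2\geq2n\ \text{ in }\Omega,\qquad\Per\{r_\ell<t\}\leq P\,(t/\ell)^{n-1}.$$
Integrating the last inequality in $t$, first towards infinity and then up to $\ell$, gives
\begin{equation}\label{HK-2}
n\theta\ell^{n-1}\leq P,\qquad V\leq\frac{\ell P}n\left(1-\Big(\frac{\min r_\ell}{\ell}\Big)^n\right).
\end{equation}
Combining \eqref{HK-2} with \eqref{deficit}, we obtain
\begin{equation}\label{pinch}
P=n\theta\ell^{n-1}(1+O(\ell^{-\beta})),\qquad V=\theta\ell^n(1+O(\ell^{-\beta})),\qquad\min r_\ell=o(\ell).
\end{equation}

Let $p_\ell$ minimize $r_\ell$. Then $\Omega$ contains a ball $B(p_\ell,(1-o(1))\ell)$, whose volume is thus at most $(\theta+o(1))\ell^n$. This forces $d_o(p_\ell)=o(\ell)$. Otherwise, rescaling by $\max\{\ell,d_o(p_\ell)\}$ and using Bishop-Gromov, we would find a unit ball of volume at most $\theta$ centered in $\Co^*$. This is absurd, because its preimage in $\RR^n$ contains two distinct unit balls. So $B(o,10L)\subset\Omega$, where $L$ is a power of $2$ in $[\ell/40,\ell/20]$.

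\begin{claim}\label{claim-3}
$\fint_{A_L}|r_\ell^2-u|\lesssim L^{2-\beta/4}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-3}]
The measure $\mu:=\Delta r_\ell^2-2n$ on $\Omega$ is nonnegative. Testing it against $\min\{1,(\ell-r_\ell)/t\}$ and letting $t\to0$, we get $\mu(\Omega)\leq2\ell P-2nV\lesssim L^{n-\beta}$ by \eqref{pinch}. Let $w$ solve $\Delta w=2n$ with $w-r_\ell^2\in W^{1,2}_0(\Omega)$. Then $r_\ell^2\leq w\leq\ell^2$, and $|\nabla w|\lesssim L$ on $A_L$. By the Sobolev inequality,
\begin{equation}\label{torsion}
L^{-2}\int_\Omega(w-r_\ell^2)^2\lesssim\int_\Omega|\nabla(w-r_\ell^2)|^2=\int_\Omega(w-r_\ell^2)\,d\mu\lesssim L^{n+2-\beta}.
\end{equation}
As $|\nabla r_\ell^2|^2=4r_\ell^2$, it follows that $\fint_{A_L}\big||\nabla w|^2-4w\big|\lesssim L^{2-\beta/2}$. Testing the Bochner inequality
$$\Delta(|\nabla w|^2-4w)\geq2|\nabla^2w-2g|^2$$
against a good cut-off function then gives $\fint_{A_L}|\nabla^2w-2g|^2\lesssim L^{-\beta/2}$.

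Consider the equivariant map $Y:=(\langle\nabla w,\nabla x^L_i\rangle)_i$. We have
$$\nabla(Y_i-2x_i^L)=(\nabla^2w-2g)(\nabla x^L_i)+\nabla^2x^L_i(\nabla w).$$
By \eqref{local-1} and the Poincar\'e inequality, $\fint_{A_L}|Y-2x^L|\lesssim L^{1-\beta/4}$. The tangent spaces have dimension $n$, so that $\big||Y|^2-|\nabla w|^2\big|\leq|\Gram(x^L)-\Id|\,|\nabla w|^2$. The five functions $4r_\ell^2$, $4w$, $|\nabla w|^2$, $|Y|^2$ and $4|x^L|^2$ therefore agree in mean on $A_L$ up to $O(L^{2-\beta/4})$. We conclude by \eqref{global-2}.
\end{proof}

The function $r_\ell^2-u$ is subharmonic in $\Omega$. By Claim \ref{claim-3}, the mean value inequality and the maximum principle, $r_\ell^2\leq u+O(L^{2-\beta/4})$ on $B(o,L)$. Recall that $\beta>8$. As $\ell\to\infty$, a subsequence of $r_\ell$ thus converges locally uniformly to a $1$-Lipschitz function $r\geq0$ with $r^2\leq u$. Conditions (R1) and (R2) pass to the limit.

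It remains to see that $r$ is proper. The function $u-r^2$ is nonnegative and superharmonic on $X$. By the weak Harnack inequality, its mean on $B(o,L)$ is bounded independently of $L$. Its gradient is $O(L)$ on this ball, so $u-r^2=o(d_o^2)$. Hence $r=(1+o(1))d_o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-B}]
Let $x$ and $r$ be given by Propositions \ref{prop-global} and \ref{prop-radial}. Since $r^2\leq u$, the estimates \eqref{global-1} imply (C2), and therefore (C1) on $\{r>R\}$ for $R$ large. We have already noted that $N$ satisfies (C3). By Theorem \ref{theo-crit}, $X$ is a cone, so it is isometric to its asymptotic cone $\Co$.
\end{proof}

\section{Noncollapsed Ricci limit spaces}\label{sec-lim}

We deduce the local statement by blowing up at the smallest scale at which the manifold still resembles the cone.

\begin{proof}[Proof of Theorem \ref{theo-C}]
Suppose that the first assertion fails. After rescaling slowly, we find complete manifolds with $\Ric\geq-\kappa_i$, $\kappa_i\to0$, such that $(M_i,g_i,o_i)$ converges to $(\Co,0)$. Call a ball \emph{good} if, once rescaled to radius $1$, it is at pointed Gromov-Hausdorff distance at most $\delta_0$ from the unit ball of $\Co$, where $\delta_0$ is given by Lemma \ref{lem-isolated}. By this lemma, Euclidean balls are not good.

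Let $t_i$ be the infimum of those $t\in(0,1]$ for which there is $p\in B(o_i,1)$ such that $B(p,t')$ is good for all $t'\in[t,1]$. Then $t_i\to0$, and $t_i>0$ because $M_i$ is smooth. Choose such a point $p_i$ for $t=2t_i$. All small balls around a limit of $p_i$ are good, so $p_i$ converges to the vertex of $\Co$.

A subsequence of $(M_i,t_i^{-2}g_i,p_i)$ converges to a noncollapsed $\RCD(0,n)$ space $(X,o)$. By Bishop-Gromov and volume convergence, $\AVR(X)\geq1/k$. The balls $B(o,t)$, $t\geq2$, are good. By Lemma \ref{lem-isolated}, the asymptotic cones of $X$ equal $\Co$, and Theorem \ref{theo-B} shows that $X$ is isometric to $\Co$. Let $p_i'\in M_i$ converge to the vertex of $X$, so that $d(p_i,p_i')=O(t_i)$.

We claim that $(M_i,\tau_i^{-2}g_i,p_i')$ converges to $(\Co,0)$ for every sequence $\tau_i\in[t_i/2,1]$. This is clear if $\tau_i/t_i$ is bounded. If $\tau_i/t_i\to\infty$, the points $p_i$ and $p_i'$ have the same limit, so the unit ball of any limit space is good. Moreover, the balls of radius $t$ around its base point have volume exactly $\theta t^n$. Indeed, Bishop-Gromov gives one inequality by comparison with the scale $t_i$, and the other by comparison with fixed large scales. The limit is thus a cone, and it equals $\Co$ by Lemma \ref{lem-isolated}.

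For $i$ large, $B(p_i',t')$ is therefore good for all $t'\in[t_i/2,1]$. This contradicts the definition of $t_i$ and proves the first assertion. The other two follow, since a tangent cone of a noncollapsed Ricci limit space is a limit of complete $n$-manifolds with $\Ric\geq-\kappa_i$, $\kappa_i\to0$.
\end{proof}

\appendix
\section{Analysis on noncollapsed RCD spaces}\label{app}

An $\RCD(\kappa,n)$ space is called noncollapsed if its reference measure is the $n$-dimensional Hausdorff measure. This class contains complete $n$-manifolds with $\Ric\geq\kappa$ and their noncollapsed limits. Below, $X$ is a noncollapsed $\RCD(0,n)$ space with $\AVR(X)>0$. The local statements also apply to covers of open subsets of $X$.

\medskip
\noindent\textbf{(A1) Volume and topology.} The Bishop-Gromov inequality and the comparison $\Delta d_p^2\leq2n$ hold. The volume of balls is continuous under Gromov-Hausdorff convergence, almost every point has tangent cone $\RR^n$, and $\AVR(X)=1$ only for $\RR^n$ \cite{DG2}. If $t^{-n}\vol B(p,t)$ is constant, then $X$ is a cone with vertex $p$ \cite{DG1}. A cone is a noncollapsed $\RCD(0,n)$ space if and only if its cross-section is a noncollapsed $\RCD(n-2,n-1)$ space \cite{Ket}. These classes are stable under taking connected covers \cite{MW}. A noncollapsed $\RCD(\kappa,n)$ space which is close enough to a given closed Riemannian $n$-manifold is homeomorphic to it \cite{KM}.

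\medskip
\noindent\textbf{(A2) Potential theory.} The space $X$ satisfies the Poincar\'e and Sobolev inequalities. Hence the weak and strong maximum principles, the mean value inequality and the weak Harnack inequality hold, and the complement of a finite union of closed balls is regular for the Dirichlet problem \cite{BB}. Solutions of $\Delta v=\mathrm{const}$ satisfy scale-invariant interior gradient estimates, including the Cheng-Yau estimate for positive harmonic functions \cite{Jia}. The Green function of $X$ is bounded by a multiple of $d^{2-n}$ \cite{JLZ}. At every scale $t$ there are good cut-off functions, that is, with $t|\nabla\psi|+t^2|\Delta\psi|\leq C(n)$ \cite{MN}.

\medskip
\noindent\textbf{(A3) Bochner inequality.} The tangent spaces have dimension $n$ almost everywhere. If $v$ is locally Lipschitz and $\Delta v\in W^{1,2}_{loc}$, then $|\nabla v|^2\in W^{1,2}_{loc}$, $\nabla^2v\in L^2_{loc}$, $\tr\nabla^2v=\Delta v$, and \cite{Gig,Han}
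$$\tfrac12\Delta|\nabla v|^2\geq|\nabla^2v|^2+\langle\nabla v,\nabla\Delta v\rangle.$$

\medskip
\noindent\textbf{(A4) Heat flow.} We have $P_t1=1$, and $|\nabla P_t\chi|\leq(2t)^{-1/2}\sup|\chi|$ for bounded $\chi$ \cite{AGS}. If $F$ is bounded and Lipschitz with $\Delta F\leq a$, then $P_tF\leq F+at$. For bounded $\chi\geq0$, Wang's inequality \cite{Wan,Li} reads
\begin{equation}\label{harnack}
(P_t\chi(p))^2\leq P_t(\chi^2)(q)\,\exp\left(\frac{d(p,q)^2}{2t}\right).
\end{equation}

\medskip
\noindent\textbf{(A5) Convergence.} Along a converging sequence of such spaces, locally uniformly bounded harmonic functions subconverge to a harmonic function, locally uniformly and strongly in $W^{1,2}_{loc}$ \cite{AH}.

\medskip
\noindent\textbf{(A6) Isoperimetry.} A set of volume $V$ has perimeter at least $n(\omega_n\AVR(X))^{1/n}V^{1-1/n}$ \cite{BK}. By \cite[Theorem 1.1]{ANP}, the infimum of the perimeter at volume $V$ is the total perimeter of finitely many isoperimetric regions of total volume $V$. One of them, possibly empty, lies in $X$, and the others lie in pointed limits of $X$ along diverging sequences of points.

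An isoperimetric region $\Omega$ has a bounded open representative. Let $\sigma$ be the signed distance to its boundary, negative inside. By \cite{APPS}, there is $H\in\RR$, called a mean curvature barrier, such that $j(t):=1+Ht/(n-1)$ satisfies $j(\sigma)\geq0$ and $\Delta\sigma\geq H/j(\sigma)$ in $\Omega$, and
\begin{equation}\label{HK}
\Per\{\sigma<t\}\leq\max\{j(t),0\}^{n-1}\Per(\Omega)\quad\text{for almost every }t\in\RR.
\end{equation}

\end{document}
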